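# A polynomial vector field with superexponentially many hyperbolic periodic orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold asked whether the number of periodic orbits of period at most $t$ of a polynomial vector field in a compact ball is bounded by an exponential function of $t$. We show that it is not, even when only hyperbolic orbits are counted. One fixed polynomial field has at least $\exp(c_0t\sqrt{\log\log t})$ such orbits for every large $t$.

## 1. Introduction

For a vector field $X$ and a compact ball $\mathcal B$, let $\mathcal N_{X,\mathcal B}(t)$ be the number of hyperbolic periodic orbits of $X$ that lie in $\mathcal B$ and have period at most $t$.

**The problem.** By Bézout's theorem, a polynomial map has at most exponentially many isolated points of period $n$. This fact underlies the theorem of Artin and Mazur [AM]. Arnold [Ar, Problem 1994-46] asked whether an exponential bound also holds for polynomial vector fields in a compact ball. Bézout's theorem does not apply there, because return maps are transcendental.

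**Previous results.** Superexponential growth is known for smooth systems (Rosales [R], Kaloshin [K], Berger [B]) and for real-analytic diffeomorphisms (Asaoka [As]). These constructions use the freedom of an infinite-dimensional space of systems. They give no polynomial example, since a polynomial approximation is only guaranteed to keep finitely many of the orbits.

Exponential upper bounds for flows are known under dynamical hypotheses. They hold for expansive flows [BW], and for an open and dense set of star flows and the classical Lorenz system [MRW]. To my knowledge, the fastest growth previously known for a polynomial field in a compact ball was exponential, as produced by a horseshoe.

**Theorem.** There are a real polynomial vector field $X$ on $\mathbb R^{95}$, a compact ball $\mathcal B$ and $c_0>0$ such that
$$\mathcal N_{X,\mathcal B}(t)\ \ge\ \exp\big(c_0\,t\sqrt{\log\log t}\,\big)\qquad\text{for all sufficiently large }t.\tag{1}$$

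**Corollary.** A bound of the form (1) also holds

(a) for a polynomial field on $\mathbb R^{96}$ that points strictly inward on $\partial\mathcal B$;

(b) for a quadratic field on some $\mathbb R^n$.

The field $X$ also has non-isolated periodic orbits, which are not counted. I make no claim about generic polynomial fields or about the least possible dimension.

**Method.** The dynamical mechanism resembles that of the blue sky catastrophes of Shilnikov, Shilnikov and Turaev [SST]. There, a continuum of homoclinic orbits is split all at once by an amount $\mu\alpha(\theta)$. The transverse variables return with size $\mu^\nu$, $\nu>1$, which is negligible compared with the splitting. After rescaling, the conditions on $\alpha$ involve only $\alpha'/\alpha$, however small $\mu$ is.

We split continua of periodic orbits. One field must serve all periods, so we make $\mu$ a phase variable that records the size of the splitting, and we feed it back through the factor $\mu^\nu$ (Section 2).

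We then need a splitting function that oscillates superexponentially fast. Its harmonics will come from solutions of a Pell equation, and the first has order at least $e^L$. Extracting these harmonics from a theta series by plain averaging takes time of order $L$. A sieve reduces the time to $O(L/\sqrt{\log\log L})$ (Sections 3 and 4). Theta series generated by differential equations were used earlier for undecidability results, by Buser and Scarpellini and by Shevchenko, Liu and Liu; see [SLL, §8].

## 2. From sampled equations to periodic orbits

Fix an integer $k\ge2$. A *scheme of size $T$* is a sequence of integers $(m_0,\dots,m_T)$ such that $m_0=1$, $m_j=0$ for all other multiples $j$ of $k$, and $\sum|m_j|\le T$. Put
$$\Omega_T=\{s\in\mathbb C:\ -1<\operatorname{Re}s<T+1,\ |\operatorname{Im}s|<1\},\qquad \mathbf e(s)=e^{2\pi is/k}.$$

### 2.1 One field that draws all the contours

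**Lemma 1.** There are a polynomial field $Y$ on $\mathbb R^3$, a compact invariant set $\Lambda$, a polynomial $w:\mathbb R^3\to\mathbb C$ with $w(w^k-1)\ne0$ on $\Lambda$, and a constant $C$, with the following property. For every scheme of size $T$ there are

- a hyperbolic periodic solution $b(t)\in\Lambda$ of least period $t_*\le CT$, and
- a $t_*$-periodic curve $s(t)\in\Omega_T\setminus\mathbb Z$ with $\mathbf e(s(t))=w(b(t))$,

such that $s$ has winding number $m_j$ about $j$ for $0\le j\le T$.

*Proof.* Take an alphabet whose $2k+2$ letters $a$ label the following paths $\gamma_a:[0,1]\to\mathbb C$, all starting at $i/4$.

- Two paths are the segments to $i/4\pm k$.
- For each $0\le l<k$ and each orientation, one path goes horizontally to $l+i/4$, once around the circle $|s-l|=1/4$, and back.

Each $\mathbf e\circ\gamma_a$ is a loop based at $\mathbf e(i/4)$.

Some smooth field on $\mathbb R^3$ contains a suspended Smale horseshoe with $2k+2$ branches. Such a hyperbolic set persists, up to orbit equivalence, under $C^1$-small perturbations [KH]. So some polynomial field $Y$ has a hyperbolic set $\Lambda$ that is orbit equivalent to the suspension of the full shift on our alphabet. Write its points as $((a_n)_{n\in\mathbb Z},u)$ with $0\le u\le1$. The time spent on one letter is bounded.

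The function $w_0((a_n),u)=\mathbf e(\gamma_{a_0}(u))$ is continuous on $\Lambda$. By the Stone–Weierstrass theorem, there is a polynomial $w$ with $w=w_0\,\mathbf e(\eta)$ on $\Lambda$, where $\eta$ is continuous and $|\eta|<1/8$.

Given a scheme, form a word that moves right $\lfloor T/k\rfloor$ times, makes $m_j$ signed turns about each $j$ on the way, and moves back. Its length is at most $3T$. The positive turn with $l=0$ occurs exactly once, so the word is not a proper power. Let $b$ be the corresponding periodic solution.

The concatenated path $s_0(t)$ is closed, has the required winding numbers, and stays at distance at least $1/4$ from $\mathbb Z$ and from $\partial\Omega_T$. So $s=s_0+\eta(b)$ works. ∎

Write $Yw$ for the derivative of $w$ along $Y$, and define
$$\sigma=\frac{k}{2\pi i}\frac{Yw}{w},\qquad \kappa_l=\frac1{2\pi i}\frac{Yw}{w-\mathbf e(l)}\quad(0\le l<k).$$
Then $\dot s=\sigma(b)$ and $\kappa_l(b)\,dt=\frac1{2\pi i}\,d\log(\mathbf e(s)-\mathbf e(l))$. By the residue theorem, every function $\psi$ holomorphic on $\Omega_T$ satisfies
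$$\int_0^{t_*}\kappa_l(b(t))\,\psi(s(t))\,dt=\sum_{j\equiv l\ (\mathrm{mod}\ k)}m_j\,\psi(j).\tag{2}$$
This identity is exact, although $Y$ and $w$ were obtained by approximation.

### 2.2 Splitting the continuum

Fix the following data:

- a complex polynomial field $f$ on $\mathbb C^n$ whose last component is zero, with complex-time flow $\Phi^s$;
- complex polynomial maps $\Pi_l:\mathbb C^n\to\mathbb C^{n_l}$ for $0\le l<k$;
- a real polynomial map $\Psi:\prod_l\mathbb C^{n_l}\to\mathbb C^n$;
- a constant $K$.

The function $\mu(Z)=\operatorname{Re}Z_n$ is a first integral of $f$. For a scheme, set
$$S_l(Z)=\sum_{j\equiv l\ (\mathrm{mod}\ k)}m_j\,\Pi_l(\Phi^jZ),\qquad S=(S_0,\dots,S_{k-1}),\qquad H=\Psi\circ S.$$
Call a point $Z_*$ *$C$-good* for a scheme of size $T$ if, with $\varepsilon=|\mu(Z_*)|$, the following hold.

**(G1)** The solution $\Phi^sZ_*$ is holomorphic and bounded by $K$ on $\Omega_T$, and $|S(Z_*)|\le K$.

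**(G2)** $H(Z_*)=Z_*$ and $0<\varepsilon\le e^{-CT}$.

**(G3)** Every eigenvalue $\rho$ of the real derivative $DH(Z_*)$ is real and satisfies $|\rho-1|\ge\varepsilon$.

**Proposition 2.** Let $d=2n+2\sum n_l$. There are a polynomial field $X$ on $\mathbb R^{3+d}$, a ball $\mathcal B$ and a constant $C$, depending only on the data, with the following property. If a scheme of size $T$ has $N_0$ $C$-good points whose balls $\{|Z-Z_*|\le|\mu(Z_*)|\}$ are pairwise disjoint, then $\mathcal N_{X,\mathcal B}(CT)\ge N_0$.

*Proof.* Put $a=2d+4$ and $\nu=2a$. With $r=(r_0,\dots,r_{k-1})$ and $r_l\in\mathbb C^{n_l}$, consider
$$\begin{aligned}
\dot b&=Y(b),\\
\dot Z&=\sigma(b)f(Z)+\mu(Z)^\nu\,\kappa_0(b)\,\big(\Psi(r)-Z\big),\\
\dot r_l&=\mu(Z)^\nu\big(\kappa_l(b)\,\Pi_l(Z)-\kappa_0(b)\,r_l\big).
\end{aligned}\tag{3}$$
Let $X$ be this field multiplied by $|w|^2|w^k-1|^2$. Then $X$ is polynomial. Over $\Lambda$ the factor lies between two positive constants. It therefore preserves hyperbolic periodic orbits there and changes their periods by a bounded factor. So it suffices to study (3).

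Fix a scheme, the curves $b(t),s(t)$ of Lemma 1, and a good point $Z_*$. We take $C$ large in terms of the data; in particular $\varepsilon$ is as small as we need.

*Step 1: the averaged field.* Substitute $Z=\Phi^{s(t)}U$ and put $y=(U,r)\in\mathbb R^d$. The substitution is $t_*$-periodic. The last two lines of (3) become $\dot y=\mu(U)^\nu g(t,y)$, where
$$g=\Big(\kappa_0\,\big(D\Phi^{s}(U)\big)^{-1}\big(\Psi(r)-\Phi^{s}U\big),\ \ \big(\kappa_l\,\Pi_l(\Phi^{s}U)-\kappa_0r_l\big)_l\Big).$$
Let $y_*=(Z_*,S(Z_*))$. Apply Gronwall's inequality along segments from $0$ in the convex set $\Omega_T$. By (G1), $\Phi^sU$ is holomorphic and bounded by $K+1$ for $s\in\Omega_T$ and $|U-Z_*|\le e^{-C_1T}$, where $C_1$ depends only on the data. The variational equations bound its first three $U$-derivatives, and $(D\Phi^s)^{-1}$, by $e^{O(T)}$. So for large $C$, (G2) gives
$$\int_0^{t_*}\sup_{|y-y_*|\le\varepsilon}\|D_y^jg\|\,dt\le\varepsilon^{-1}\qquad(j=0,1,2).\tag{4}$$
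For fixed $y$, the coefficients of the $\kappa_l$ in $g$ are holomorphic in $s$. By (2) and $\Phi^0=\mathrm{id}$,
$$F(y):=\int_0^{t_*}g(t,y)\,dt=\big(\Psi(r)-U,\ S(U)-r\big).$$
Thus $F(y_*)=0$. Let $J=DF(y_*)$. By (4), $\|J\|\le\varepsilon^{-1}$.

*Step 2: the spectrum of $J$.* If $z\ne-1$ is an eigenvalue of
$$J=\begin{pmatrix}-I&D\Psi\\ DS&-I\end{pmatrix},$$
then $\rho=(z+1)^2$ is an eigenvalue of $DH(Z_*)$. If $\rho<0$, then $\operatorname{Re}z=-1$. If $\rho>0$, then $z=-1\pm\sqrt\rho$, and (G3) gives $|z|\ge\varepsilon/3$. So all eigenvalues of $J$ satisfy $|\operatorname{Re}z|\ge\varepsilon/3$.

In the rest of the proof, implied constants depend only on $d$. The inequality $\|Q^{-1}\|\le\|Q\|^{d-1}/|\det Q|$ gives
$$\|(J-z)^{-1}\|=O(\varepsilon^{1-2d})\qquad\text{if }|z|\le2/\varepsilon\text{ and }|\operatorname{Re}z|\le\varepsilon/6.\tag{5}$$

*Step 3: rescaling.* Let $\chi(y)=(\mu(U)/\mu(Z_*))^\nu$. Since $\nu$ is even, the equation is $\dot y=\varepsilon^\nu\chi g$. By (4),
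$$\int_0^{t_*}\sup_{|y-y_*|\le\varepsilon}\|D_y^j(\chi g)\|\,dt=O(\varepsilon^{-1-j})\qquad(j=0,1,2).$$
Let $\mathcal D=\{|y-y_*|\le\varepsilon^a\}$. For $0\le t\le t_*$, solutions starting in $\mathcal D$ satisfy
$$y(t)-y(0)=O(\varepsilon^{\nu-1}),\qquad \partial y(t)/\partial y(0)=I+O(\varepsilon^{\nu-2}).$$
Insert these estimates in the integral form of the equation. The period map is $y\mapsto y+\varepsilon^\nu G(y)$, with $\|G-\chi F\|_{C^1(\mathcal D)}=O(\varepsilon^{\nu-4})$.

The map $\chi F$ vanishes at $y_*$ and has derivative $J$ there. Its second derivative is $O(\varepsilon^{-3})$. Hence
$$G(y_*)=O(\varepsilon^{\nu-4}),\qquad DG=J+O(\varepsilon^{2d+1})\ \text{ on }\mathcal D.\tag{6}$$
By (5) and (6), the map $y\mapsto y-J^{-1}G(y)$ has Lipschitz constant $O(\varepsilon^2)$ on $\mathcal D$ and moves $y_*$ by $O(\varepsilon^{a+1})$. It is therefore a contraction of $\mathcal D$ into itself, and $G$ has a zero $\hat y\in\mathcal D$.

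This zero gives a periodic orbit of (3) of period $t_*$. Along it $b\in\Lambda$ and $|Z|,|r|\le K+1$, so it lies in a fixed ball $\mathcal B$.

*Step 4: hyperbolicity.* The system is a skew product. The multipliers of the orbit are those of $b$ and the numbers $1+\varepsilon^\nu z$, where $z$ is an eigenvalue of $DG(\hat y)$. Such a $z$ satisfies $|z|\le2/\varepsilon$.

If $|1+\varepsilon^\nu z|=1$, then $|\operatorname{Re}z|=\varepsilon^\nu|z|^2/2\le\varepsilon/6$. By (5) and (6), $DG(\hat y)-z$ is then invertible, a contradiction. So the orbit is hyperbolic.

Finally, good points with disjoint balls give different points $\hat y$. These lie on different orbits, because $t_*$ is the least period of $b$. ∎

## 3. A Pell equation and a short filter

Let $\lambda$ be a large power of $2$, let $L=\lambda^2$, and put
$$q(x,u)=L(2x^2-u^2)+x.$$
Then
$$8L\,q(x,u)+1=(4Lx+1)^2-2(2Lu)^2.\tag{7}$$

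The next lemma is a form of the classical divisibility property of Pell sequences.

**Lemma 3.** The integer zeros of $q$ are $(0,0)$ and points $(x_j,\pm u_j)$, $j\ge1$, where $(x_j)$ and $(u_j)$ are strictly increasing sequences of positive integers. For large $L$, we have $N:=x_1\ge e^L$.

*Proof.* The integer solutions of $\mathsf x^2-2\mathsf y^2=1$ are $(\pm \mathsf x_n,\pm \mathsf y_n)$, $n\ge0$, where $\mathsf x_n+\mathsf y_n\sqrt2=(3+2\sqrt2)^n$. All $\mathsf x_n$ are odd, $\mathsf y_n\equiv2\pmod4$ for odd $n$, and
$$\mathsf y_{2n}=2\mathsf x_n\mathsf y_n,\qquad \mathsf x_{2n}=1+4\mathsf y_n^2.$$
So the $2$-adic valuation satisfies $v_2(\mathsf y_n)=v_2(n)+1$ for $n\ge1$. Hence $2L\mid \mathsf y_n$ exactly when $L\mid n$. In that case $\mathsf x_n\equiv1$ and $-\mathsf x_n\not\equiv1\pmod{4L}$.

By (7), the zeros are as stated, with $x_j=(\mathsf x_{jL}-1)/(4L)$ and $u_j=\mathsf y_{jL}/(2L)$. Finally, $\mathsf x_L\ge5^L/2$. ∎

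The next lemma is the source of the superexponential gain.

**Lemma 4.** For large $L$ there are integers $0<c<M\le L^{1/10}$ and a polynomial $P(z)=\sum P_jz^j\in\mathbb Z[z]$ such that, with $\zeta=e^{2\pi i/M}$:

1. $P(\zeta^{\,q(x,u)+c})=0$ for all $(x,u)\in\mathbb Z^2$, and in particular $P(\zeta^c)=0$;
2. $P'(\zeta^c)\ne0$;
3. $\sum|P_j|\le M^5$ and $1\le\deg P=O(M/\sqrt{\log\log L})$.

*Proof.* Let $y=(\log L)/30$. Let $M=\prod p^2$, over the primes $p\le y$ with $p\equiv\pm3\pmod8$. The product of all primes up to $y$ is at most $4^y$, so $M\le16^y\le L^{1/10}$.

By Mertens' theorem for arithmetic progressions, $\sum_{p\mid M}1/p=\frac12\log\log y+O(1)$. So Euler's function satisfies
$$\varphi(M)=O(M/\sqrt{\log\log L}).\tag{8}$$

Let $R\subset\mathbb Z/M$ consist of the residues $r$ such that, for each prime $p\mid M$, either $p\nmid r$ or $p^2\mid r$. The set $R$ contains the units and is stable under multiplication by units. Also
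$$\frac{|R|}{\varphi(M)}=\prod_{p\mid M}\Big(1+\frac1{p(p-1)}\Big)\le e^{1/2}<2.$$

For $p\mid M$, the number $2$ is not a square modulo $p$. If $p$ divides $\mathsf x^2-2\mathsf y^2$, it therefore divides both $\mathsf x$ and $\mathsf y$. So every value of this form lies in $R$ modulo $M$. Choose $0<c<M$ with $8Lc\equiv1\pmod M$. By (7),
$$q+c\equiv c(8Lq+1)\in R.$$

Put $D=|R|+\varphi(M)$. Then $D\le3\varphi(M)\le M$ for large $L$. In the unknowns $P_0,\dots,P_{D-1}$, consider the $|R|$ equations
$$\sum_{r\in R}\zeta^{rl}P(\zeta^r)=0\qquad(0\le l<|R|).$$
Their coefficients $\sum_{r\in R}\zeta^{r(l+j)}$ are Galois-invariant algebraic integers. So they are rational integers, of absolute value at most $M$.

Siegel's lemma [BG, Lemma 2.9.1] says that $m<D$ homogeneous linear equations in $D$ unknowns, with integer coefficients bounded by $M$, have a nonzero integer solution bounded by $(DM)^{m/(D-m)}$. We obtain $P\ne0$ with $|P_j|\le M^4$. By Vandermonde's determinant, $P(\zeta^r)=0$ for every $r\in R$. Together with (8), this proves 1 and 3.

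The root $\zeta^c$ is primitive. If $P'(\zeta^c)=0$, then by Galois conjugation all primitive $M$-th roots of unity are multiple roots of $P$. This gives at least $|R|+\varphi(M)=D>\deg P$ roots with multiplicity, which is impossible. ∎

## 4. Proof of the Theorem

### 4.1 Polynomial equations for the theta function

Let
$$\Theta(z,\tau)=\sum_{x\in\mathbb Z}e^{i\tau x^2+ixz},\qquad \ell_j=\partial_z^j\log\Theta,\qquad W=(\Theta,\ell_1,\dots,\ell_5,1/\ell_3).$$

**Lemma 5.** The map $W$ is holomorphic near, and bounded on, the set $\{1\le\operatorname{Im}z\le3,\ 4\le\operatorname{Im}\tau\le6\}$. There are polynomial maps $F_1,F_2:\mathbb C^7\to\mathbb C^7$ with $\partial_zW=F_1(W)$ and $\partial_\tau W=F_2(W)$.

*Proof.* We use classical facts [WW, Chapters XX–XXI]. The zeros of $\Theta$ are $\pi+\tau+2\pi\mathbb Z+2\tau\mathbb Z$. Moreover
$$\ell_2=e_0(\tau)-\wp(z-\pi-\tau),$$
where $\wp$ has periods $2\pi,2\tau$ and $e_0$ does not depend on $z$. So the zeros of $\Theta$ and $\ell_3$ lie in $\pi\mathbb Z+\tau\mathbb Z$, which misses our set. Boundedness follows from $2\pi$-periodicity in both variables.

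The identity $\wp'''=12\wp\wp'$ gives $\ell_5/\ell_3=12(e_0-\ell_2)$. Differentiating, we get $\ell_6=\ell_4\ell_5/\ell_3-12\ell_3^2$. Hence the $\mathbb C$-algebra generated by the components of $W$ is closed under $\partial_z$.

The heat equation $\Theta_\tau=-i\Theta_{zz}$ gives
$$\partial_\tau\Theta=-i\Theta(\ell_2+\ell_1^2),\qquad \partial_\tau\ell_j=-i\,\partial_z^j(\ell_2+\ell_1^2).$$
So the algebra is also closed under $\partial_\tau$. ∎

### 4.2 The data

Nothing in this subsection depends on $L$. Take $k=7$ and
$$Z=(p_1,\dots,p_5,\ \theta,\ V,A,B,\ E,I,\ \xi)\in\mathbb C^{30},$$
where $V,A,B\in\mathbb C^7$ have components numbered from $0$. Thus $\mu=\operatorname{Re}\xi$. The field $f$ keeps the $p_j$, $\theta$ and $\xi$ constant, and
$$V'=\theta F_1(V),\qquad A'=p_2F_1(A)+2p_4F_2(A),\qquad B'=-p_4F_2(B),$$
$$E'=ip_5E,\qquad I'=p_2A_0A_1B_0.$$
Take
$$\Pi_0=(p_1,p_2,\theta),\quad\Pi_1=V,\quad\Pi_2=p_1,\quad\Pi_3=p_2,\quad\Pi_4=(p_2,p_3),\quad\Pi_5=p_2,\quad\Pi_6=EI.$$
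Then $\sum n_l=16$, so $d=92$ and the total dimension is $95$.

Write $r_0=(\tilde p_1,\tilde p_2,\tilde\theta)$ and $W^\circ=W(2i,5i)$. Define $\Psi(r)$ by its components:

| Component | Value |
|---|---|
| $p_1$ | $\tilde p_1+1-r_2$ |
| $p_2$ | $\tilde p_2+\frac{2\pi}7\tilde p_1-r_3$ |
| $(p_3,p_4)$ | $r_4$ |
| $p_5$ | $r_5$ |
| $(V,B,E,I)$ | $(W^\circ,W^\circ,1,0)$ |
| $A$ | $r_1$ |
| $\theta$ | $\operatorname{Re}\tilde\theta+\operatorname{Im}r_6$ |
| $\xi$ | $\operatorname{Re}r_6$ |

Let $K$ be the absolute constant found in §4.4. Proposition 2 then gives $X$, $\mathcal B$ and $C$.

### 4.3 The scheme

For large $L$, take $M,c,P$ from Lemma 4 and put
$$h=\lceil2L/M\rceil,\qquad\omega=\frac{2\pi}{7hM},\qquad s_j=6+7hj.$$
Then $2L\omega<1$ and $e^{i\omega s_j}=e^{6i\omega}\zeta^j$. Define
$$(m_0,\dots,m_5)=(1,1,M,h,\lambda,c),\qquad m_{s_j}=P_j,$$
and let all other entries be zero. This is a scheme of size $T=\max(6+7h\deg P,\ \sum|m_j|)$. We have $h\le3L/M$ and $M^5\le\lambda=\sqrt L$. So Lemma 4(3) gives
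$$T=O\big(L/\sqrt{\log\log L}\big).\tag{9}$$
In particular, $T\le L$ for large $L$.

### 4.4 The splitting function

For $\theta\in[0,1]$ and $|\xi|\le1$, let $Z(\theta,\xi)$ be the point whose other coordinates are
$$p=(1/M,\ \omega,\ \lambda\omega,\ L\omega,\ c\omega),\quad V=B=W^\circ,\quad A=W(2i+\theta,5i),\quad E=1,\quad I=0.$$
By Lemma 5, its trajectory on $\Omega_T$ is
$$V(s)=W(2i+\theta s,\,5i),\qquad A(s)=W(2i+\theta+\omega s,\ 5i+2L\omega s),$$
$$B(s)=W(2i,\ 5i-L\omega s),\qquad E(s)=e^{ic\omega s}.$$
These functions are bounded by an absolute constant. So is $I(s)$, because $I'=O(\omega)$ and $\omega T\le1$.

Put $a_{x,u}=x\,e^{-5x^2-2x-5u^2-2u}$. Since $\Theta\ell_1=\Theta_z$, multiplying the two theta series gives
$$I'(s)=i\omega\sum_{x,u}a_{x,u}\,e^{ix\theta}e^{i\omega q(x,u)s}.$$
The series converges absolutely and uniformly on $\Omega_T$. Therefore
$$I(s)=i\omega s\,\alpha(\theta)+\sum_{q(x,u)\ne0}a_{x,u}e^{ix\theta}\,\frac{e^{i\omega q(x,u)s}-1}{q(x,u)},\qquad \alpha(\theta):=\sum_{q(x,u)=0}a_{x,u}e^{ix\theta}.$$

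Now compute $S_6=\sum_jP_jE(s_j)I(s_j)$. A term with $q\neq0$ contributes a linear combination of $P(\zeta^{q+c})$ and $P(\zeta^c)$. Both vanish by Lemma 4. The remaining term gives
$$S_6(Z(\theta,\xi))=\Gamma\alpha(\theta),\qquad\Gamma=\frac{2\pi i}{M}\,e^{6ic\omega}\,\zeta^cP'(\zeta^c).\tag{10}$$
By Lemma 4, $0<|\Gamma|\le2\pi\sqrt L$.

By Lemma 3,
$$\alpha(\theta)=\sum_{j\ge1}a_je^{ix_j\theta},\qquad a_j=2x_je^{-5x_j^2-2x_j}\,e^{-5u_j^2}\cosh2u_j>0.$$
Put $\mu_0=|\Gamma|a_1$ and $\beta=\arg\Gamma$. The function $e^{-5u^2}\cosh2u$ decreases for $u\ge1$, and $x_1=N\ge e^L$. So for large $L$,
$$\Gamma\alpha(\theta)=\mu_0\big(e^{i(N\theta+\beta)}+\eta(\theta)\big),\qquad0<\mu_0\le e^{-N},\tag{11}$$
where
$$|\eta|,\ |\eta'|\le\sum_{x>N}x^2e^{-5(x^2-N^2)}\le\tfrac1{10}.$$

The other samples at $Z(\theta,\xi)$ are
$$S_0=(1/M,\omega,\theta),\quad S_1=W(2i+\theta,5i),\quad S_2=1,\quad S_3=\tfrac{2\pi}{7M},\quad S_4=(\lambda\omega,L\omega),\quad S_5=c\omega.\tag{12}$$
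All samples are bounded. So (G1) holds at every $Z(\theta,\xi)$, with an absolute constant $K$.

### 4.5 Good points

Let $\Delta(\theta)=\operatorname{Im}(\Gamma\alpha(\theta))$. At least $N/4$ of the intervals
$$\{\theta:\ |N\theta+\beta-j\pi|\le\pi/4\},\qquad j\in\mathbb Z,$$
lie in $[0,1]$. By (11), $\Delta$ changes sign on each of them. Choose a zero $\theta_*$ in each, and put
$$Z_*=Z\big(\theta_*,\ \operatorname{Re}(\Gamma\alpha(\theta_*))\big),\qquad\varepsilon=|\mu(Z_*)|.$$
By (11),
$$\mu_0/2\le\varepsilon\le2\mu_0,\qquad N\mu_0/2\le|\Delta'(\theta_*)|\le2N\mu_0.$$
For large $L$, this gives
$$0<\varepsilon\le e^{-CT},\qquad 2\varepsilon\le|\Delta'(\theta_*)|\le\tfrac14.\tag{13}$$
As in [SST], the amplitude $\mu_0$ cancels in the comparison of $\Delta'$ with $\varepsilon$, so no quantitative lower bound on it is needed.

The chosen zeros are at least $\pi/(2N)$ apart. So the balls of radius $\varepsilon$ about the points $Z_*$ are disjoint. Substituting (10) and (12) into $\Psi$ gives $H(Z_*)=Z_*$. This proves (G2).

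For (G3), order the coordinates as
$$p_1,\ \dots,\ p_5,\ V,\ B,\ E,\ I,\ \operatorname{Im}\theta,\ (\operatorname{Re}\theta,A),\ \xi.$$
The first five components of $H$ are
$$(1-M)p_1+1,\qquad(1-h)p_2+\tfrac{2\pi}7p_1,\qquad\lambda p_2,\qquad\lambda p_3,\qquad cp_2.$$
The components $V,B,E,I,\operatorname{Im}\theta$ of $H$ are constant, and no component depends on $\xi$. So $DH(Z_*)$ is block triangular. Outside the block $(\operatorname{Re}\theta,A)$, its eigenvalues are $1-M$, $1-h$ and $0$, which satisfy (G3).

The sample $S_6$ does not depend on the coordinate $\theta$, and $S_1$ does not depend on $A$. So the remaining block is
$$\begin{pmatrix}1&\mathbf v\\ \mathbf u&0\end{pmatrix},\qquad \mathbf v=\partial_A\operatorname{Im}S_6,\quad \mathbf u=\partial_{\operatorname{Re}\theta}S_1.$$
By (10), (12) and the chain rule, $\mathbf v\mathbf u=\Delta'(\theta_*)$. Each nonzero eigenvalue $\rho$ of the block therefore satisfies $\rho(\rho-1)=\Delta'(\theta_*)$. By (13), $\rho$ is real, $|\rho|\le2$, and
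$$|\rho-1|\ge|\Delta'(\theta_*)|/2\ge\varepsilon.$$
This proves (G3).

### 4.6 Counting

By Proposition 2 and (9), there is a constant $C_2$ such that
$$\mathcal N_{X,\mathcal B}\big(C_2L/\sqrt{\log\log L}\,\big)\ge N/4\ge e^L/4$$
for every large power $L$ of $4$.

Given large $t$, let $L$ be the largest power of $4$ not exceeding $t\sqrt{\log\log t}/C_2$. Then $L\ge t$, so $C_2L/\sqrt{\log\log L}\le t$. Also $L\ge t\sqrt{\log\log t}/(4C_2)$. This proves (1). ∎

## 5. Proof of the Corollary

Let $D$ be the degree of $X$. Both parts use standard constructions.

**(a)** We use the Poincaré compactification. For $v=(y,y_0)\in\mathbb R^{95}\times\mathbb R$, put $\hat X(v)=(y_0^DX(y/y_0),0)$, and consider the polynomial system
$$\dot v=|v|^2\hat X-\langle\hat X,v\rangle v+(1-|v|^2)v.$$
Then $\frac{d}{dt}|v|^2=2|v|^2(1-|v|^2)$. So the field points inward on $|v|=2$, and the unit sphere is invariant and exponentially attracting.

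On the upper hemisphere, the chart $x=y/y_0$ carries the field to $(1+|x|^2)^{(1-D)/2}X(x)$. The orbits counted in (1) thus remain hyperbolic, and their periods change by a bounded factor.

**(b)** Introduce variables $y_\gamma$ for multi-indices with $1\le|\gamma|\le D$, where $y_{e_i}=x_i$. For $|\gamma|\ge2$, choose $i$ with $\gamma_i>0$ and put $\delta_\gamma=y_\gamma-x_iy_{\gamma-e_i}$. Put $\delta_\gamma=0$ for $|\gamma|=1$. The set $\{\delta=0\}$ is the graph $\{y_\gamma=x^\gamma\}$.

The derivative of $x^\gamma$ along $X$ has degree less than $2D$. On the graph it therefore equals a polynomial $Q_\gamma(y)$ of degree at most $2$. For any constant $\kappa$, the quadratic system
$$\dot y_\gamma=Q_\gamma(y)-\kappa\,\delta_\gamma$$
preserves the graph and restricts to $X$ on it.

Its linearization in the normal coordinates is $\dot\delta=\big(A(x)-\kappa(I+B(x))\big)\delta$. Here $A$ and $B$ do not depend on $\kappa$, and $B$ is strictly triangular. Choose a weighted Euclidean norm in which $\|B(x)\|\le1/2$ on $\mathcal B$. For large $\kappa$, the normal directions then contract uniformly over $\mathcal B$.

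So the orbits counted in (1) lift to hyperbolic orbits with the same periods, all lying in a fixed ball. ∎
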